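\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{nodesignation}[theorem]{}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\m{{\mathfrak m}}
\def\f{{\mathbf f}}
\def\hgt{\operatorname{ht}}
\def\rank{\operatorname{rank}}
\begin{document}

\centerline{\bf Second Main Theorem for Generic Hypersurfaces}
\centerline{\bf in an Arbitrary Projective Manifold}

\bigbreak
\tableofcontents

\setcounter{section}{-1}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{\sc Introduction}

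We prove that an entire curve meets a generic hypersurface as often as the First Main Theorem allows, up to an error which is polylogarithmic in the degree. The ambient manifold is arbitrary, and ``generic'' refers to the Zariski topology. The same argument gives hyperbolicity in polynomial degree, and an inequality for hypersurfaces whose coefficients move.

Throughout the paper $M$ is a complex projective manifold of dimension $n\geq2$, $H$ is a very ample line bundle on $M$, and $d\geq 3$ is an integer. We put
$$
k=\left\lceil 18\,n(n+1)^2\log d\right\rceil,\qquad c=21\,n\,k^2 .
$$
These numbers depend on $M$ only through $n$, and $c<4\cdot10^4\,n^7(\log d)^2$. The notations of value distribution theory are collected in \ref{notations}.

\begin{theorem}\label{smt}
There is a nonempty Zariski open subset $U$ of $|dH|$ with the following property. If $D\in U$ and $f:\C\to M$ is a nonconstant holomorphic map whose image is not contained in $D$, then
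$$
(d-c)\,T(r,f)\leq N_k(r,f,D)+O\left(\log^+T(r,f)+\log r\right)\quad\|.
$$
In particular, if $f$ is transcendental, its defect with respect to $D$ is at most $c/d$.
\end{theorem}

\begin{theorem}\label{hyperbolic}
Suppose that $d>c$, which is the case for all $d\geq(10n)^8$. Then a generic $D\in|dH|$ is Kobayashi hyperbolic, and $M-D$ is hyperbolically embedded in $M$.
\end{theorem}

\begin{theorem}\label{moving}
There are a constant $C$ and a nonempty Zariski open subset $U'$ of $H^0(M,dH)^{k+1}$ with the following property. Let $\psi$ be a meromorphic function on $\C$ with values in $H^0(M,dH)$ such that $\left(\psi(z_0),\psi'(z_0),\cdots,\psi^{(k)}(z_0)\right)\in U'$ for some $z_0$. Let $f:\C\to M$ be a nonconstant holomorphic map, and let $\sigma(z)$ be the value of the section $\psi(z)$ at $f(z)$. Then
$$
(d-c)\,T(r,f)\leq N_k(r,\sigma)+C\,T(r,\psi)+O\left(\log^+T(r,f)+\log r\right)\quad\|.
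$$
If $\sigma\equiv0$, the inequality holds with the term $N_k(r,\sigma)$ omitted.
\end{theorem}

\begin{nodesignation}{\it Griffiths's Conjecture and Earlier Second Main Theorems.}\end{nodesignation}
Griffiths \cite{Gr72} conjectured that the defect of a Zariski dense entire curve with respect to a smooth hypersurface of degree $d$ in $\P_n$ is at most $(n+1)/d$. The order $1/d$ cannot be improved. For example, an exponential parametrization of a general line can be made to omit two points of $D$, and then has defect $2/d$.

Siu proved that generic hypersurfaces of high degree in $\P_n$ and their complements are hyperbolic \cite{Si15}. In \S5 of that paper he derived Second Main Theorems from jet differentials, and observed that the resulting estimates are far from the conjectured ones. Huynh, Vu and Xie \cite{HVX19}, and Brotbek and Deng \cite{BD19}, later obtained $T(r,f)\leq N_1(r,f,D)$, up to the usual error term, for generic $D$ of high degree. This bounds the defect by $1-1/d$. Theorem \ref{smt} bounds it by $O_n\left((\log d)^2/d\right)$, which is the conjectured order up to the factor $(\log d)^2$.

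We do not prove Griffiths's conjecture itself. Our hypersurface is generic, our constant is $c$ instead of $n+1$, and our truncation level is $k$ instead of $1$.

\begin{nodesignation}{\it Degree Bounds and Moving Coefficients.}\end{nodesignation}
Brotbek \cite{Br17}, and Brotbek and Deng \cite{BD19}, extended Siu's hyperbolicity theorems to an arbitrary ambient manifold. In that generality the degree bounds known to us grow at least exponentially in $n$ (see \cite{De20}, \cite{Dm20}). Theorem \ref{hyperbolic} gives a polynomial bound.

For $M=\P_n$ better bounds are known. B\'erczi and Kirwan \cite{BK24} have a polynomial bound of lower degree. For large $n$, Guo, Hou and Xie \cite{GHX26} reach the optimal degrees $2n-2$ and $2n+1$ outside a set of equations of measure zero.

Siu also asked about entire solutions of a polynomial equation whose coefficients vary slowly, and he treated this question under an osculation condition on the solution \cite[\S5.II]{Si15}. Theorem \ref{moving} imposes no condition on the solution. In exchange, the $k$-jet of the coefficients, and not just their value, has to be generic at one point.

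\begin{nodesignation}{\it Technique of One Special Hypersurface.}\end{nodesignation}
The general scheme of the proof is Brotbek's \cite{Br17}. Wronskians define line bundles on a compactified jet space. One checks that a suitable combination of them is nef for one hypersurface of Fermat type with polynomial coefficients, and then uses the openness of ampleness. Hypersurfaces of this type go back to Masuda and Noguchi \cite{MN96}.

The equation of the special hypersurface has the form $\sum a_\iota y^\iota$, where the $y^\iota$ are monomials in high powers $y_0,\cdots,y_n$ of sections of $H$. A jet lying in the hypersurface gives linear equations of small height for the vector $\Phi=(y^\iota)$. In \cite{Br17} and \cite{BD19} these equations determine $y$ up to finitely many possibilities, and passing from the height of the equations to the height of $y$ loses a large factor. The two ideas below avoid this loss.

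\begin{nodesignation}{\it Long Jets and Lacunary Exponents.}\end{nodesignation}
The first idea is to take the order of the jets at least twice the number of monomials. A dimension count then shows that, at every jet, the linear equations have a solution space of dimension at most $2n$. A subspace of small dimension which contains $\Phi$ has large height, because neighboring monomials satisfy relations of low degree. These are the relations behind the variational method of Clemens \cite{Cl86} and Voisin \cite{Vo96}, and behind Siu's slanted vector fields. The corresponding height bound for the full Veronese embedding is used in \cite{GHX26}.

The second idea is to let the exponents grow geometrically as one moves away from each pure power. The number of monomials is then only $O_n(\log d)$. If $\Phi$ is often close to a subspace of small dimension, that subspace must reproduce $\Phi$ up to some scale, and its height is then comparable with this scale. This is Lemma \ref{lacunary}.

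\begin{nodesignation}\label{notations}{\it Notations and Terminology.}\end{nodesignation}
Line bundles are written additively, and pullbacks are often denoted by the same letter. We embed $M$ by $|H|$ and regard a section of $jH$ as a function, homogeneous of degree $j$, on the punctured cone over $M$. A holomorphic map $f:\C\to M$ has a holomorphic lift $\f$ to this punctured cone, and
$$
T(r,f)=\frac1{2\pi}\int_0^{2\pi}\log\|\f(re^{i\theta})\|\,d\theta+O(1).
$$
For a meromorphic function $\sigma\not\equiv0$, $N_k(r,\sigma)$ is the counting function of its zeros, a zero of order $p$ being counted $\min(p,k)$ times. If $D=\{F=0\}$, then $N_k(r,f,D)=N_k(r,F(\f))$. In Theorem \ref{moving}, $\sigma$ is the function $\psi(z)(\f(z))$, and $T(r,\psi)$ is the sum of the characteristic functions of the coordinates of $\psi$ in a fixed basis. The sign $\|$ means that an inequality holds for large $r$ outside a set of finite measure.

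For a holomorphic map $g$ from $\C$ to a projective variety and a ${\mathbb Q}$-line bundle $L$, the characteristic function $T(r,g,L)$ is linear in $L$ up to $O(1)$. We use three standard facts (see \cite{NW14}).
\begin{itemize}
\item[(N1)] If some section of a positive multiple of $L$ does not vanish identically along $g$, then $T(r,g,L)$ is bounded below.
\item[(N2)] Suppose that $L$ is generated by finitely many sections, whose ratios along $g$ are those of meromorphic functions $G_\alpha$, not all zero. Let $N(r)$ be the counting function of the maximum of the pole divisors of the $G_\alpha$. Then
$$
T(r,g,L)\leq\frac1{2\pi}\int_0^{2\pi}\log\max_\alpha|G_\alpha(re^{i\theta})|\,d\theta+N(r)+O(1).
$$
\item[(N3)] For a meromorphic function $\chi\not\equiv0$ and $j\geq1$, the mean of $\log^+|\chi^{(j)}/\chi|$ on $|z|=r$ is $O(\log^+T(r,\chi)+\log r)\ \|$.
\end{itemize}

Theorems \ref{smt} and \ref{moving} are trivial when $d\leq c$. From now on we assume that $d>c$.

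\section{\sc Heights of Subbundles and Lacunary Monomials}

In this section $\Gamma$ is a compact Riemann surface. The {\it height} of a subbundle $\Lambda$ of a trivial bundle $\cO^s$ on $\Gamma$ is
$$
\hgt\Lambda=-\deg\Lambda=\deg(\cO^s/\Lambda)\geq0 .
$$
A coherent sheaf on $\Gamma$ which is generically generated by global sections has nonnegative degree. Consequently a subsheaf of a globally generated vector bundle $\cG$ has degree at most $\deg\cG$.

\begin{lemma}\label{kernel}{\rm (Upper Bound for the Height of a Kernel)}
Let $\cG$ be a globally generated vector bundle on $\Gamma$ and $\cL$ a line bundle of nonnegative degree. Let $v_1,\cdots,v_s$ be meromorphic sections of $\cG\otimes\cL$ whose poles are bounded by effective divisors $B_1,\cdots,B_s$. Let $\Lambda\subset\cO^s$ be the subbundle of linear relations among them. Then
$$
\hgt\Lambda\leq\deg\cG+s\deg\cL+\sum_i\deg B_i .
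$$
\end{lemma}

\begin{proof}
Let $\cR'$ be the image of $\bigoplus\cO(-B_i)$ in $\cO^s/\Lambda$. Its colength is at most $\sum\deg B_i$. The $v_i$ identify $\cR'$ with a subsheaf of $\cG\otimes\cL$ of rank at most $s$. Hence $\deg\cR'\leq\deg\cG+s\deg\cL$.
\end{proof}

\begin{nodesignation}\label{monomials}{\it The Lacunary Monomials.}\end{nodesignation}
Write
$$
d=(k+1)\delta+e,\qquad k\leq e\leq2k .
$$
Then $1\leq\delta\leq d$. Define integers $0=e_0<e_1<\cdots<e_m=\delta$ by
$$
e_{j+1}=\min\left(\delta,\ e_j+\max\left(1,\left\lfloor\frac{e_j}{4n}\right\rfloor\right)\right).
$$
Let $\cI$ be the set of the monomials
$$
Y_a^{\delta-e_i}Y_b^{e_i}\qquad(0\leq a,b\leq n,\ \ 0\leq i\leq m)
$$
in indeterminates $Y_0,\cdots,Y_n$. For a nonempty $J\subset\{0,\cdots,n\}$, let $\cI_J$ consist of the members of $\cI$ which involve only the $Y_a$ with $a\in J$.

We claim that $m+1\leq9n\log d$. If $\delta\leq8n$, then $m=\delta$ and the claim is clear. Otherwise $e_{8n}=8n$, and each later step except possibly the last multiplies $e_j$ by at least $1+\frac1{8n}$. Therefore $m-1-8n\leq(8n+1)\log\frac{\delta}{8n}$, which gives $m+1\leq(8n+1)\log\delta$. The claim follows, and so
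\begin{equation}\label{count}
|\cI|\leq(n+1)^2(m+1)\leq k/2 .
\end{equation}

\begin{lemma}\label{lacunary}{\rm (Lower Bound for Heights)}
Let $\cL$ be a line bundle of degree $\lambda$ on $\Gamma$. Let $y_a$ $(a\in J)$ be sections of $\cL$, none identically zero and with no common zero. Let $\Phi=(y^\iota)_{\iota\in\cI_J}$ be the section of $\cO^{\cI_J}\otimes\cL^\delta$ obtained by evaluating the monomials. Let $\Lambda_0\subset\Lambda$ be subbundles of $\cO^{\cI_J}$ such that
$$
\rank\Lambda_0\leq2n,\qquad\rank\Lambda\leq\rank\Lambda_0+1,
$$
and suppose that $\Phi$ takes its values in $\Lambda$. Then
$$
\delta\lambda\leq\hgt\Lambda+4(n+1)\hgt\Lambda_0+5n(n+1)\lambda .
$$
\end{lemma}

\begin{proof}
Put $\beta=\hgt\Lambda_0$ and $\cR=\cO^{\cI_J}/\Lambda_0$. For $a\in J$ and $0\leq j\leq m$, let $\cI_{a,j}$ be the set of the monomials $Y_a^{\delta-e_i}Y_b^{e_i}$ with $b\in J$ and $i\leq j$. Let $\Lambda_{a,j}\subset\cO^{\cI_{a,j}}$ be the subbundle which is generically the coordinate projection of $\Lambda_0$, and let $\cR_{a,j}=\cO^{\cI_{a,j}}/\Lambda_{a,j}$.

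The projection induces a surjection $\cR\to\cR_{a,j}$. Its kernel is generically generated by the images of the omitted basis vectors. Hence
$$
\hgt\Lambda_{a,j}=\deg\cR_{a,j}\leq\beta .
$$
The projection of $\Phi$ is $y_a^{\delta-e_j}\Phi_{a,j}$, where $\Phi_{a,j}$ has the components $y_a^{e_j-e_i}y_b^{e_i}$. Among these are all the $y_b^{e_j}$ with $b\in J$. So $\Phi_{a,j}$ vanishes nowhere, and it spans a subbundle isomorphic to $\cL^{-e_j}$.

\medbreak\noindent{\it Step 1. If $\Phi_{a,j}$ takes its values in $\Lambda_{a,j}$, then}
\begin{equation}\label{scale}
e_j\lambda\leq2\beta+4n\lambda .
\end{equation}
Denote by $\kappa_{b,i}$ the coordinate of $\cO^{\cI_{a,j}}$ which belongs to $Y_a^{\delta-e_i}Y_b^{e_i}$. For $b\in J-\{a\}$ and $i<j$, put $g=e_{i+1}-e_i$ and consider the homomorphism
$$
y_b^{\,g}\,\kappa_{b,i}-y_a^{\,g}\,\kappa_{b,i+1}:\ \cO^{\cI_{a,j}}\longrightarrow\cL^{g}.
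$$
Here $g\leq\max(1,e_j/4n)$. At the generic point of $\Gamma$, the common kernel of these homomorphisms is the line spanned by $\Phi_{a,j}$. So we can select $\rank\Lambda_{a,j}-1$ of them which together give a generic isomorphism from $\Lambda_{a,j}/\cL^{-e_j}$ to the direct sum of their targets. It follows that
$$
e_j\lambda-\hgt\Lambda_{a,j}=\deg\left(\Lambda_{a,j}/\cL^{-e_j}\right)\leq2n\max\left(1,\frac{e_j}{4n}\right)\lambda\leq\left(2n+\frac{e_j}2\right)\lambda .
$$
This proves (\ref{scale}).

If for some $a$ the hypothesis of Step 1 holds with $j=m$, then $\delta\lambda\leq2\beta+4n\lambda$ and the lemma is proved. We may therefore assume that for each $a\in J$ there is a smallest index $j(a)$ for which the image of $\Phi_{a,j(a)}$ in $\cR_{a,j(a)}\otimes\cL^{e_{j(a)}}$ is not identically zero. Let $B_a$ be the zero divisor of this image.

\medbreak\noindent{\it Step 2. We have $\deg B_a\leq4\beta+5n\lambda$.}

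The line bundle $\cO(B_a)\otimes\cL^{-e_{j(a)}}$ is a subsheaf of the globally generated bundle $\cR_{a,j(a)}$. Hence $\deg B_a\leq\beta+e_{j(a)}\lambda$. If $j(a)=0$, we are done. Otherwise (\ref{scale}) holds for $j=j(a)-1$. Since $n\geq 2$, we have $e_{j+1}\leq\frac98e_j+1$, and so
$$
e_{j(a)}\lambda\leq\tfrac94\beta+\left(\tfrac92n+1\right)\lambda\leq3\beta+5n\lambda .
$$

\medbreak\noindent{\it Step 3.} The image of $\Phi$ in $\cR\otimes\cL^\delta$ is not identically zero. Let $B$ be its zero divisor. At a point where $y_a\neq0$, the map $\cR\to\cR_{a,j(a)}$ shows that the multiplicity of $B$ is at most that of $B_a$. The $y_a$ have no common zero, so $B\leq\sum_{a\in J}B_a$.

By the assumption on the ranks, $\Lambda/\Lambda_0$ is the line subbundle $\cO(B)\otimes\cL^{-\delta}$ of $\cR$. Thus $\hgt\Lambda=\beta+\delta\lambda-\deg B$, and
$$
\delta\lambda\leq\hgt\Lambda+\deg B\leq\hgt\Lambda+(n+1)(4\beta+5n\lambda).\qedhere
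$$
\end{proof}

\section{\sc Compactified Jet Space and Wronskian Line Bundles}

Fixed and moving coefficients are treated together by means of a parameter $\mu\in\{0,1\}$. Let $\tilde M=M\times\C^\mu$, and identify $M$ with $M\times\{0\}$. If $\mu=1$, we write $t$ for the coordinate of $\C$. If $\mu=0$, all positive powers of $t$ are to be omitted. For $x\in M$, let $(\cO_x,\m_x)$ be the local ring of $\tilde M$ at $x$.

Let $\cJ_j$ be the vector bundle on $M$ of $k$-jets of sections of $jH$ over $\tilde M$. Its fiber at $x$ is a free module of rank one over $\cO_x/\m_x^{k+1}$. Let $V_j$ be the space of polynomials in $t$ of degree at most $k$ with coefficients in $H^0(M,jH)$. So $V_j=H^0(M,jH)$ when $\mu=0$. Each $F\in V_j$ has a jet ${\rm jet}(F)$, which is a section of $\cJ_j$.

Since $H$ is very ample, the products of $j$ sections of $H$ generate all $k$-jets on $M$ when $j\geq k$. In particular $V_j$ then generates $\cJ_j$.

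\begin{lemma}\label{divisible}
Let $\ell$ be a nonzero section of $H$ and $p\geq k$. The section ${\rm jet}(\ell^p)$ of $\cJ_p$ is divisible by $\ell^{p-k}$. Put $u_\ell={\rm jet}(\ell^d)/\ell^{d-k}$. The bundle $\cJ_d\otimes(k-d)H$ is generated by finitely many of the sections $t^iu_\ell$ $(0\leq i\leq k)$, and the $\ell$ can be taken from any given dense subset of $H^0(M,H)$.
\end{lemma}

\begin{proof}
In a local trivialization of $H$, write the jet of $\ell$ at $x$ as $\ell(x)+\nu$ with $\nu\in\m_x$. Then the jet of $\ell^p$ is $\sum_{i\leq k}\binom pi\ell(x)^{p-i}\nu^i$. This proves the divisibility.

Fix $x$. The $\ell$ in the given dense subset with $\ell(x)\neq0$ are still dense, so their $d$-th powers span ${\rm Sym}^dH^0(M,H)$. The corresponding $t^iu_\ell$ therefore span the fiber at $x$. Finitely many suffice for all $x$, by compactness.
\end{proof}

\begin{nodesignation}{\it The Space of Jets up to Reparametrization.}\end{nodesignation}
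Consider the pairs $(x,I)$, where $x\in M$ and $I$ is the kernel of a surjective homomorphism $\cO_x\to\C[\zeta]/(\zeta^{k+1})$. They are the regular $k$-jets of curves in $\tilde M$, based on $M$ and taken up to reparametrization. They form a constructible set of dimension $n+(n+\mu-1)k$ in the Grassmann bundle of rank $k+1$ quotients of $\cJ_0$. Let $\cP$ be the closure of this set, with its reduced structure. It is a projective variety, and
\begin{equation}\label{dimension}
\dim\cP\leq nk+n .
\end{equation}
To be an ideal is a closed condition. So every point of $\cP$ is a pair $Z=(x,I)$, where $I\supset\m_x^{k+1}$ is an ideal of colength $k+1$ in $\cO_x$. Nothing else about the boundary points will be needed.

The spaces $(\cJ_j)_x/I(\cJ_j)_x$ form a vector bundle $\cE_j$ of rank $k+1$ on $\cP$. We write $F|_Z$ for the image of $F\in V_j$ in the fiber at $Z$.

Let $\cX$ be the variety of pairs $(Z,\Xi)$, where $\Xi$ is a line in the fiber of $\cE_d$ at $Z$. On $\cX$ we define
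$$
\cF=\cE_d\otimes(k-d)H,\qquad\cG=(\cE_d/\Xi)\otimes(k-d)H,
$$
$$
\Delta=\det\cF,\qquad Q=\det\cG,\qquad A=Q+\Delta+H .
$$
By Lemma \ref{divisible}, the bundles $\cF$ and $\cG$ are generated by the sections $t^iu_\ell$. The morphism defined by $H$ determines $x$. Given $x$, the Pl\"ucker morphism defined by $\Delta$ determines $I$. Given $Z$, the one defined by $Q$ determines $\Xi$. The product of the three morphisms is thus injective, and therefore $A$ is ample.

Finally, let $\P(V_d)$ be the space of lines in $V_d$, and put
$$
\cY=\left\{(Z,\Xi,[F])\in\cX\times\P(V_d)\ \Big|\ F|_Z\in\Xi\right\}.
$$
This is a closed algebraic subset. We denote its fiber over $[F]$ by $\cY_F$. If $F|_Z=0$, the line $\Xi$ is arbitrary.

\section{\sc Construction of the Special Hypersurface}

Choose sections $\tau_0,\cdots,\tau_n$ of $H$ with no common zero, and put $y_a=\tau_a^{k+1}$. With $\delta$, $e$ and $\cI$ as in \ref{monomials}, we consider the elements
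$$
F_0=\sum_{\iota\in\cI}a_\iota\,y^\iota\in V_d\qquad(a_\iota\in V_e).
$$

\begin{lemma}\label{corank}{\rm (Few Relations at Every Jet)}
A generic choice of the $a_\iota$ has the following property. Let $Z=(x,I)\in\cP$, and let $J$ be a nonempty set of indices such that $\tau_a(x)\neq0$ for $a\in J$. Then the space of linear relations among the vectors $(a_\iota y^\iota)|_Z$, $\iota\in\cI_J$, has dimension less than $2n$.
\end{lemma}

\begin{proof}
Fix $J$ and put $s=|\cI_J|$. We may assume that $s\geq2n$. Fix $Z$ as in the statement. Each $y^\iota$ with $\iota\in\cI_J$ is a unit at $x$, and $e\geq k$. So the linear map which sends $(a_\iota)$ to the $(k+1)\times s$ matrix with columns $(a_\iota y^\iota)|_Z$ is surjective.

The matrices whose kernel has dimension at least $2n$ have codimension $2n(k+1-s+2n)$. By (\ref{count}) and (\ref{dimension}),
$$
2n(k+1-s+2n)\geq nk+2n>\dim\cP .
$$
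Hence the tuples $(a_\iota)$ which fail at some $Z$ lie in a proper algebraic subset. There are only finitely many $J$.
\end{proof}

We fix such a choice, with $F_0\neq0$. We put $c_1=(8n+11)k^2$ and
$$
L=Q+4(n+1)\Delta-(d-c_1)H .
$$

\begin{proposition}\label{nef}
The line bundle $L$ is nef on $\cY_{F_0}$.
\end{proposition}

\begin{proof}
Let $\Gamma\to\cY_{F_0}$ be a holomorphic map from a compact Riemann surface. We pull everything back to $\Gamma$. We write $Z=(x,I)$ and $\Xi$ for the varying point, and $h=\deg H\geq0$.

Let $J$ be the set of those $a$ for which $\tau_a(x)$ is not identically zero on $\Gamma$. The sections $y_a(x)$, $a\in J$, have no common zero. They are sections of the line bundle $(k+1)H$, of degree $\lambda=(k+1)h$.

If $a\notin J$, then $y_a\in\m_x^{k+1}$ at every point of $\Gamma$. So the terms of $F_0$ with $\iota\notin\cI_J$ restrict to zero on $Z$. For $\iota\in\cI_J$ define
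$$
v_\iota=\frac{(a_\iota y^\iota)|_Z}{y^\iota(x)} .
$$
This is a meromorphic section of $\cE_d\otimes(e-d)H=\cF\otimes(e-k)H$, and
\begin{equation}\label{relation}
\sum_{\iota\in\cI_J}y^\iota(x)\,v_\iota=F_0|_Z\in\Xi .
\end{equation}
The monomial $y^\iota$ involves at most two of the $\tau_a$. By Lemma \ref{divisible}, the poles of $v_\iota$ are bounded by $k$ times the sum of their divisors on $\Gamma$. This divisor has degree at most $2kh$.

Let $\Lambda_0\subset\cO^{\cI_J}$ be the bundle of linear relations among the $v_\iota$. Let $\Lambda$ be the bundle of linear relations among their images in $\cG\otimes(e-k)H$. Then $\Lambda_0\subset\Lambda$ and $\rank\Lambda\leq\rank\Lambda_0+1$. Lemma \ref{corank}, applied at a general point of $\Gamma$, gives $\rank\Lambda_0<2n$. By (\ref{relation}), the vector $\Phi=(y^\iota(x))$ takes its values in $\Lambda$.

Since $0\leq e-k\leq k$ and $3k|\cI_J|\leq2k^2$, Lemma \ref{kernel} gives
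$$
\hgt\Lambda_0\leq\deg\Delta+2k^2h,\qquad\hgt\Lambda\leq\deg Q+2k^2h .
$$
Insert these bounds in Lemma \ref{lacunary} and use $(k+1)\delta\geq d-2k$. The result is
$$
(d-2k)h\leq\deg Q+4(n+1)\deg\Delta+\left((8n+10)k^2+5n(n+1)(k+1)\right)h .
$$
By the definition of $k$ we have $2k+5n(n+1)(k+1)\leq k^2$. Hence $\deg L\geq0$.
\end{proof}

\begin{proposition}\label{open}
Let $\eta>0$ be rational. There are a nonempty Zariski open subset $U$ of $\P(V_d)$ and positive integers $p,q$ such that the line bundle $p(L+\eta A)+\cO_{\P(V_d)}(q)$ on $\cY$ is generated by its global sections at every point lying over $U$.
\end{proposition}

\begin{proof}
By Proposition \ref{nef} and the ampleness of $A$, the ${\mathbb Q}$-line bundle $L+\eta A$ is ample on $\cY_{F_0}$. For any proper morphism, ampleness on a fiber is a Zariski open condition on the base, and ampleness on all fibers implies relative ampleness \cite[Theorems 1.2.17 and 1.7.8]{La04}. No flatness is required.

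So some multiple $p(L+\eta A)$ is relatively generated over a Zariski open neighborhood $U$ of $[F_0]$. Its direct image on $\P(V_d)$ is coherent, and becomes globally generated after a twist by some $\cO(q)$.
\end{proof}

\section{\sc Wronskians along Entire Curves and Proofs of the Theorems}

We apply Proposition \ref{open} with
$$
\eta=\frac1{d+2k(k+1)+1} .
$$
For $\mu=0$ the resulting set $U$ is the one in Theorem \ref{smt}. For $\mu=1$ we let $U'$ be the set of those $(F^{(0)},\cdots,F^{(k)})$ for which $\sum F^{(i)}t^i/i!$ represents a point of $U$.

\begin{nodesignation}{\it Lifting of an Entire Curve.}\end{nodesignation}
Let $f:\C\to M$ be a nonconstant holomorphic map.
\begin{itemize}
\item If $\mu=0$, let $\psi$ be a constant with $[\psi]\in U$, and put $\Psi(z)=\psi$.
\item If $\mu=1$, let $\psi$ be as in Theorem \ref{moving}, and put $\Psi(z)=\sum_{i\leq k}\psi^{(i)}(z)t^i/i!$.
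\end{itemize}
In both cases let $\sigma(z)=\psi(z)(\f(z))$. Choose a section $\ell_0$ of $H$ with $\ell_0(\f)\not\equiv0$. Put $\xi=\sigma$ if $\sigma\not\equiv0$, and $\xi=\ell_0(\f)^d$ if $\sigma\equiv0$. In the second case we set $N_k(r,\sigma)=0$.

Where $f'(z)\neq0$, the germ $\zeta\mapsto f(z+\zeta)$ (if $\mu=0$), or $\zeta\mapsto(f(z+\zeta),\zeta)$ (if $\mu=1$), defines a point $Z(z)$ of $\cP$. The lift $\f$ identifies the fiber of $\cE_d$ at $Z(z)$ with $\C[\zeta]/(\zeta^{k+1})$. Under this identification $\Psi(z)|_{Z(z)}$ is the Taylor polynomial of $\sigma(z+\zeta)$.

Let $\Xi(z)$ be the line spanned by the Taylor polynomial of $\xi(z+\zeta)$. Then
$$
g(z)=\left(Z(z),\Xi(z),[\Psi(z)]\right)
$$
is a point of $\cY$ for $z$ outside a discrete set. Its Pl\"ucker coordinates are meromorphic in $z$, so $g$ extends to a holomorphic map $\C\to\cY$. Its image meets the part of $\cY$ lying over $U$.

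Below, $S(r)$ denotes any function bounded above by
$$
C\,T(r,\psi)+O\left(\log^+T(r,f)+\log r\right)\quad\|,
$$
with $C$ depending only on $(M,H,d)$. When $\mu=0$, the term $T(r,\psi)$ is bounded.

\begin{lemma}\label{wronskian}
We have
\begin{align*}
T(r,g,\Delta)&\leq k(k+1)\,T(r,f)+S(r),\\
T(r,g,Q)&\leq k(k+1)\,T(r,f)+N_k(r,\sigma)+S(r).
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{divisible} we can generate $\cF$ by finitely many sections $t^iu_\ell$ with $\ell(\f)\not\equiv0$. At $Z(z)$, such a section is the column of the first $k+1$ Taylor coefficients in $\zeta$ of
$$
\zeta^i\,\frac{\ell(\f(z+\zeta))^d}{\ell(\f(z))^{d-k}} .
$$
The entries of this column are entire functions of $z$, again by Lemma \ref{divisible}. Let $w$ be the column of the first $k+1$ Taylor coefficients of $\xi(z+\zeta)/\xi(z)$.

Along $g$, the generating sections of $\Delta$ have the same ratios as the determinants
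$$
\det(u^{(0)},\cdots,u^{(k)}),
$$
and those of $Q$ have the same ratios as the determinants
$$
\det(w,u^{(1)},\cdots,u^{(k)}).
$$
Here the $u^{(j)}$ run over the chosen columns.

Multiply all the power series by $\left(\ell_0(\f(z))/\ell_0(\f(z+\zeta))\right)^d$. This is a unipotent operation on the columns, so it changes no determinant. Put
$$
\chi=\frac{\xi}{\ell_0(\f)^d},\qquad\chi_\ell=\frac{\ell(\f)^d}{\ell_0(\f)^d}.
$$
The new entries of $w$ are constant multiples of the $\chi^{(j)}/\chi$. The new entries of the column $t^iu_\ell$ are constant multiples of the $\ell(\f)^k\chi_\ell^{(j)}/\chi_\ell$.

The characteristic functions of $\chi$ and the $\chi_\ell$ are $O(T(r,f)+T(r,\psi))$. So by (N3), the mean on $|z|=r$ of the logarithm of the largest determinant is at most $k(k+1)T(r,f)+S(r)$ for $\Delta$. For $Q$ it is at most $k^2T(r,f)+S(r)$.

The determinants for $\Delta$ have no poles. Those for $Q$ have only the poles of $w$. At a zero of $\xi$ of order $p$, such a pole has order at most $\min(p,k)$. At a pole of $\xi$, which is necessarily a pole of $\psi$, it has order at most $k$. Their counting function is therefore at most $N_k(r,\xi)+S(r)$. If $\sigma\not\equiv0$, then $N_k(r,\xi)=N_k(r,\sigma)$. If $\sigma\equiv0$, then $N_k(r,\xi)\leq k\,T(r,f)+O(1)$. Both inequalities now follow from (N2).
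\end{proof}

\begin{nodesignation}\label{proof_smt}{\it Proof of Theorems \ref{smt} and \ref{moving}.}\end{nodesignation}
The $i$-th derivative of a meromorphic function has characteristic at most $i+1$ times that of the function, up to the error term in (N3). So the characteristic function of $z\mapsto[\Psi(z)]$ is $S(r)$. Proposition \ref{open} and (N1) then give $-T(r,g,L+\eta A)\leq S(r)$. In other words,
$$
(d-c_1)\,T(r,f)\leq T(r,g,Q)+4(n+1)\,T(r,g,\Delta)+\eta\,T(r,g,A)+S(r).
$$

By Jensen's formula $N_k(r,\sigma)\leq d\,T(r,f)+S(r)$. Lemma \ref{wronskian} and the choice of $\eta$ therefore give
$$
\eta\,T(r,g,A)\leq T(r,f)+S(r).
$$
Applying Lemma \ref{wronskian} to the other two terms, we obtain
$$
\left(d-c_1-(4n+5)k(k+1)-1\right)T(r,f)\leq N_k(r,\sigma)+S(r).
$$
Since $(4n+5)k+1\leq k^2$ and $n\geq2$,
$$
c_1+(4n+5)k(k+1)+1\leq(12n+17)k^2\leq c .
$$
We have proved that
\begin{equation}\label{final}
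(d-c)\,T(r,f)\leq N_k(r,\sigma)+S(r),
\end{equation}
including the case $\sigma\equiv0$. For $\mu=0$ this is the inequality of Theorem \ref{smt}, and for $\mu=1$ it is Theorem \ref{moving}. For transcendental $f$ we have $\log r=o(T(r,f))$, which gives the bound $c/d$ for the defect.\qed

\begin{nodesignation}{\it Proof of Theorem \ref{hyperbolic}.}\end{nodesignation}
Take $\mu=0$ and $D\in U$. Suppose that $f$ is a nonconstant entire curve contained in $D$ or in $M-D$. After composing with the exponential function we may assume that $f$ is periodic. Then $T(r,f)\geq\varepsilon r$ for some $\varepsilon>0$ and all large $r$. In both cases $N_k(r,\sigma)=0$, and (\ref{final}) becomes
$$
(d-c)\,T(r,f)\leq O\left(\log^+T(r,f)+\log r\right)\quad\|.
$$
This is impossible, because $d>c$.

So neither $D$ nor $M-D$ contains a nonconstant entire curve. By Brody's theorem \cite{Bo78}, $D$ is Kobayashi hyperbolic. By Green's theorem \cite{Ge77}, the absence of entire curves from both $D$ and $M-D$ implies that $M-D$ is hyperbolically embedded in $M$.

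It remains to check the numerical assertion. We have $k\leq43\,n^3\log d$, and hence $c<4\cdot10^4\,n^7(\log d)^2$. At $d=(10n)^8$ the right-hand side is less than $d$, because $(\log 10n)^2<39n$. The function $d/(\log d)^2$ increases from there on.\qed

\end{document}
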